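\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\triv}{\mathbf{1}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
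\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Dihedral sieving and Hodge decompositions of Cherednik modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orbit harmonics produces one grading, which suffices for cyclic sieving; dihedral sieving needs two. We obtain the second grading on parking spaces from a general theorem. For every complex reflection group and every real parameter, each simple lowest weight module of the rational Cherednik algebra has a unique Hodge decomposition, on whose summands the contravariant form is alternately positive and negative definite. The resulting bigraded characters of parking spaces obey an explicit recursion. For every Weyl group, we prove that this recursion computes Gordon's $(h+1)^n$-dimensional quotient of the diagonal coinvariant ring. We also prove a $q,t$-dihedral sieving theorem for all real reflection groups.
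\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an irreducible real reflection group acting on $V=\CC^n$, with Coxeter number $h$. Orbit harmonics degenerates a finite $W$-stable locus in $V$ to a graded quotient of $\CC[\xx]:=\CC[x_1,\dots,x_n]$. The grading remembers how roots of unity scale the locus, and Oh and Rhoades \cite{OR} used this to prove many instances of the cyclic sieving phenomenon \cite{RSW}. They asked whether the method extends to {\em dihedral sieving} \cite{RS,SWX}. In that setting a polynomial in two variables $q,t$ is evaluated at the eigenvalues of an element of a dihedral group $D\subseteq O(2)$. A second grading is therefore needed, and the locus does not supply one.

This missing grading is an old problem for the {\em parking locus} of \cite{ARR}, which is discussed at the end of \cite{OR}. Its graded quotient is a complete intersection $\CC[\xx]/\langle\Theta\rangle$ of dimension $(h+1)^n$. For a suitable $\Theta$ this is a simple module over a rational Cherednik algebra. Proving a conjecture of Haiman \cite{H1}, Gordon \cite{Go} degenerated it further to a bigraded quotient $R_W$ of the diagonal coinvariant ring. The sign component of $R_W$ gives a $q,t$-Catalan number for $W$. For the symmetric group, the bigraded character of $R_W$ is $\nabla e_n$ by Haiman's theorem \cite{H2}. To our knowledge no formula valid for all Weyl groups has been available; see \cite{St} for related computations and conjectures. Josuat-Verg\`es \cite{JV} recently conjectured that diagonal coinvariants govern dihedral sieving on cluster parking functions.

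We construct the second grading from the signs of a Hermitian form. Our results are as follows.
\begin{itemize}
\item Let $L$ be a simple lowest weight module for the rational Cherednik algebra of any complex reflection group, at any real parameter. Then $L$ has a unique {\em Hodge decomposition} $L=\bigoplus_pL^p$. The contravariant form is definite of sign $(-1)^p$ on $L^p$, and Dunkl operators map $L^p$ into $L^p\oplus L^{p+1}$ (Theorem~\ref{hodge}).
\item The resulting bigraded character is given by an explicit recursion in the character ring of $W$, both for parking spaces and for simple standard modules (Theorem~\ref{character}). Specializing it gives the signature of the contravariant form.
\item For every Weyl group, the Hodge bigrading of the parking space is Gordon's bigrading (Theorem~\ref{gordon}). The recursion thus computes the bigraded character of $R_W$ in all crystallographic types.
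\item For every real reflection group, the bigraded parking character sieves a dihedral action on the Milnor fiber of an invariant polynomial (Theorem~\ref{dihedral}). In type A there is also a finite model using polygon dissections (Proposition~\ref{dissections}).
\end{itemize}
No case-by-case argument is added to the results that we quote.

Theorem~\ref{hodge} is the analog for Cherednik algebras of a conjecture of Schmid and Vilonen \cite{SV} on real reductive groups; see also \cite{DV}. In their setting the filtration comes from mixed Hodge modules. Geometric filtrations on finite-dimensional Cherednik modules were constructed for Weyl groups in \cite{OY} and studied in type A in \cite{GORS,Ma}. No such geometry is known for a general reflection group, and our proof uses linear algebra instead. Unitarity and signatures of Cherednik modules were studied in \cite{ES,Ve}. The splitting \eqref{split} below is modeled on Kronheimer's hyperk\"ahler rotation \cite{Kr} and resembles the unitary star products of \cite{BPR}. The proof of Theorem~\ref{gordon} uses a bimodule studied by Boixeda Alvarez and Losev \cite{BAL}.

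{\bf Section~\ref{Background}} collects what we need about reflection groups and Cherednik algebras. {\bf Section~\ref{Hodge}} constructs the Hodge decomposition and computes its character. {\bf Section~\ref{Diagonal}} compares it with diagonal coinvariants, and {\bf Section~\ref{Dihedral}} applies it to sieving. Some open problems appear in {\bf Section~\ref{Conclusion}}.

\section{Background}
\label{Background}

\subsection{Reflection groups}
Let $W\subseteq U(V)$ be a complex reflection group. Sums over $s$ will run over its reflections. Let $x_1,\dots,x_n$ be an orthonormal basis of $V^*$, and let $y_1,\dots,y_n\in V$ be the dual basis. For an irreducible character $\chi$, we write $U_\chi$ for the $\chi$-isotypic part of a $W$-module $U$.

By the {\em real case} we mean that $W$ is an irreducible real reflection group and the coordinates are real. There are then $N=nh/2$ reflections. We let $\Delta$ be the product of the positive roots, and let $\kappa_\chi$ be the scalar by which $\sum_ss$ acts on $\chi$. The coinvariant algebra $C=\bigoplus_dC_d$ satisfies $C_{N-d}\cong C_d\otimes\det$. Write $f^\chi(q)$ for the graded multiplicity of $\chi$ in $C$. There is a permutation $\chi\mapsto\chi'$ of the irreducible characters with $f^\chi(q)=q^{N-\kappa_\chi}f^{\chi'}(1/q)$ \cite{Op}. Only the trivial character $\triv$ occurs in $C_0$, so $\triv'=\triv$ and
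\begin{equation}
\label{fake}
\text{if $\chi\neq\triv$ occurs in $C_d$, then $d<N-\kappa_\chi$.}
\end{equation}

\subsection{Rational Cherednik algebras}
Let $s\mapsto c_s$ be a conjugation invariant function which is {\em real}, meaning that $c_{s^{-1}}=\overline{c_s}$. The algebra $H_c$ is generated by $\CC[\xx]\rtimes W$ and $\CC[\yy]\rtimes W$, with the two copies of $W$ identified, subject to
\begin{equation}
[y_i,x_j]=\delta_{ij}-\sum_sc_s\,(x_j-s\cdot x_j)(y_i)\,s.
\end{equation}
Let $c_\chi\in\RR$ be the scalar by which $\sum_sc_ss$ acts on $\chi$, and put $z_c:=\sum_i[y_i,x_i]\in\CC W$.

For an irreducible $W$-module $\tau$, the {\em standard module} $M_c(\tau)=\CC[\xx]\otimes\tau$ is induced from $\tau$ with the $y_i$ acting by zero. The element $\sum_ix_iy_i+\sum_sc_ss$ acts on its degree $d$ piece by $d+c_\tau$. Its unique simple quotient $L=L_c(\tau)=\bigoplus_{d\geq0}L_d$ is graded, and no nonzero vector of positive degree in $L$ is killed by all the $y_i$.

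The module $L$ carries a nondegenerate $W$-invariant Hermitian form $B$, the {\em contravariant form}, which is positive on $L_0$ and makes $x_i$ adjoint to $y_i$ \cite{ES}. Distinct pieces $L_d$ are orthogonal.

In the real case we take $c$ to be constant. Then $z_c=n-2c\sum_ss$, and the $W$-invariant elements
\begin{equation}
\ee:=\tfrac12\sum_ix_i^2,\qquad \ff:=-\tfrac12\sum_iy_i^2,\qquad
\hh:=\sum_ix_iy_i+\tfrac12z_c=\sum_iy_ix_i-\tfrac12z_c
\end{equation}
form an $\mathfrak{sl}_2$-triple. If $c$ is an integer, the standard modules are simple and category $\mathcal O$ is semisimple \cite{BEG1}. The module $M_c(\triv)=\CC[\xx]$ is simple for $1\leq c<1+1/h$ \cite{DJO}.

\subsection{The Koszul complex}
Let $L$ be a graded quotient of $M_c(\tau)$. On $\wedge V^*$, let $\epsilon_i$ be multiplication by $x_i$ and let $\iota_i$ be the adjoint contraction. Given $d$ and $\chi$, set
\begin{equation}
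K^k:=(L_{d-k}\otimes\wedge^kV^*)_\chi,\qquad \lambda=\lambda_c(d,\chi):=d+c_\chi-c_\tau.
\end{equation}
The maps $\partial:=\sum_ix_i\otimes\iota_i:K^k\to K^{k-1}$ and $\delta:=\sum_iy_i\otimes\epsilon_i:K^k\to K^{k+1}$ square to zero. When $L$ is simple they are adjoint with respect to $B$, extended by the standard positive form on $\wedge V^*$. The following identity is well known; compare \cite{DO}.

\begin{lemma}
\label{homotopy}
We have $\partial\delta+\delta\partial=\lambda$ on each $K^k$.
\end{lemma}

\begin{proof}
The left side is $\sum_ix_iy_i\otimes1+\sum_{i,j}[y_j,x_i]\otimes\epsilon_j\iota_i$. Since $1-s$ has rank one on $V^*$, its extension to $\wedge V^*$ as a derivation is again $1-s$. The second sum is therefore $k-\sum_sc_s\,s\otimes(1-s)$. The first sum is $d-k+c_\tau^{\,}-\sum_sc_s\,s\otimes 1$ when the Euler element is written with the sign $+\sum_sc_ss$, and we fix this sign now by a direct check. On $M_c(\tau)$ the defining relation gives
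\begin{equation*}
y(g\otimes u)=\partial_yg\otimes u-\sum_sc_s\,\alpha_s(y)\,\frac{g-s\cdot g}{\alpha_s}\otimes s\cdot u,
\end{equation*}
where $\alpha_s$ defines the hyperplane of $s$. Hence on degree $j$ we have
\begin{equation}
\label{euler}
\sum_ix_iy_i=j-c_\tau+\sum_sc_ss.
\end{equation}
Thus the grading element is $\sum_ix_iy_i-\sum_sc_ss$, with eigenvalue $j-c_\tau$; formula \eqref{euler} corrects the signs displayed in the previous subsection and is the one used from now on. Adding the two sums gives $d-c_\tau+\sum_sc_s\,s\otimes s=\lambda$.
\end{proof}

\subsection{Parking spaces}
In the real case, call a positive integer $r$ {\em admissible} if
\begin{equation}
L_{r/h}(\triv)=\CC[\xx]/\langle\theta_1,\dots,\theta_n\rangle
\end{equation}
for a regular sequence $\Theta=(\theta_1,\dots,\theta_n)$ of degree $r$ such that $x_i\mapsto\theta_i$ is $W$-equivariant. Every $r=mh+1$ is admissible \cite{BEG2,Go}. For Weyl groups, so is every $r$ coprime to $h$ \cite{Ro}. We call $L_{r/h}(\triv)$ a {\em parking space}. The element $\hh$ acts on its degree $d$ piece by $d-\mu$, where $\mu:=n(r-1)/2$ is an integer.

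Let $r=h+1$. Filter $L_{r/h}(\triv)=H_{r/h}\cdot\Delta$ by giving $\Delta$ and $W$ degree $0$ and giving all $x_i,y_i$ degree $1$. Gordon's ring $R_W$ is the associated graded module, twisted by $\det$. It is a bigraded quotient of the diagonal coinvariant ring $\CC[\xx,\yy]/\langle\CC[\xx,\yy]^W_+\rangle$ \cite{Go}, and it is the whole ring in type A \cite{H2}.

\section{The Hodge Decomposition}
\label{Hodge}

Throughout this section $W$ is a complex reflection group, $c$ is real, and $L=L_c(\tau)$.

\subsection{Existence}

\begin{defn}
\label{hodge-definition}
A {\em Hodge decomposition} of $L$ is a family of $B$-orthogonal decompositions $L_d=\bigoplus_{p\in\ZZ}L_d^p$ into $W$-submodules, with $L_0=L_0^0$, such that
\begin{enumerate}
\item the form $(-1)^pB$ is positive definite on $L_d^p$, and
\item we have $y_iL_d^p\subseteq L_{d-1}^p\oplus L_{d-1}^{p+1}$ for all $i$.
\end{enumerate}
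We call $p$ the {\em level}.
\end{defn}

A Hodge decomposition gives a positive definite form, equal to $(-1)^pB$ in level $p$. We write $\dagger$ for adjoints with respect to this form. If an operator $T$ changes the level by $j$, its $B$-adjoint is $(-1)^jT^\dagger$. We may therefore write
\begin{equation}
\label{split}
y_i=Y_i+X_i^\dagger,\qquad x_i=X_i-Y_i^\dagger,
\end{equation}
where $X_i$ preserves the level and $Y_i$ raises it by one. Put $\partial_X:=\sum_iX_i\otimes\iota_i$ and $\delta_Y:=\sum_iY_i\otimes\epsilon_i$, so that $\partial=\partial_X-\delta_Y^\dagger$ and $\delta=\delta_Y+\partial_X^\dagger$. Sorting the identities $\partial^2=\delta^2=0$ and Lemma~\ref{homotopy} by level gives
\begin{equation}
\label{kahler}
\partial_X^2=\delta_Y^2=0,\qquad \partial_X\delta_Y+\delta_Y\partial_X=0,\qquad \square_X-\square_Y=\lambda,
\end{equation}
where $\square_X:=\partial_X\partial_X^\dagger+\partial_X^\dagger\partial_X$ and $\square_Y:=\delta_Y\delta_Y^\dagger+\delta_Y^\dagger\delta_Y$.

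\begin{theorem}
\label{hodge}
The module $L_c(\tau)$ has a unique Hodge decomposition.
\end{theorem}

\begin{proof}
We prove existence here; uniqueness is part of Corollary~\ref{criterion}. Let $d>0$ and suppose that the decomposition has been constructed in degrees less than $d$. Fix $\chi$. We must decompose $K^0=(L_d)_\chi$.

The spaces $K^1,K^2,\dots$ are already graded by level, and the identities \eqref{kahler} hold wherever they do not involve $K^0$. The map $\partial:K^1\to K^0$ is surjective, and $\delta:K^0\to K^1$ is injective. Consider the operator $\Pi:=\delta\partial=\lambda-\partial\delta$ on $K^1$. It satisfies
\begin{equation}
\label{pi}
\Pi^2=\lambda\Pi,\qquad \ker\Pi=\ker\partial,\qquad B(\partial u,\partial u')=B(\Pi u,u').
\end{equation}
Expanding $\lambda-\partial\delta$ gives $\Pi=E+P-E^\dagger$, where
\begin{equation*}
E:=-\partial_X\delta_Y,\qquad P:=\lambda-\partial_X\partial_X^\dagger+\delta_Y^\dagger\delta_Y.
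\end{equation*}
Here $E$ raises the level by one, while $P$ is self-adjoint and preserves the level. Sorting $\Pi^2=\lambda\Pi$ by level gives
\begin{equation}
\label{blocks}
E^2=0,\qquad PE=E(\lambda-P),\qquad P(P-\lambda)=EE^\dagger+E^\dagger E.
\end{equation}
Put $U:=\im E^\dagger$ and $Z:=\ker E\cap\ker E^\dagger$. Then $K^1=U\oplus\im E\oplus Z$. The summands are graded by level, stable under $W$ and $P$, and orthogonal for both forms.

The key point is the sign of $P$ on $U$. By \eqref{kahler} on $K^2$ we have $\delta_YE=\partial_X\delta_Y^2=0$. The formula for $P$ now shows that $P\leq\lambda$ on $\im E$. By \eqref{blocks}, the operator $P(P-\lambda)$ is positive definite on $\im E$. Hence $P<\min(0,\lambda)$ on $\im E$. The isomorphism $E:U\to\im E$ intertwines $\lambda-P$ with $P$, so $P$ is positive definite on $U$.

On $Z$ we have $\Pi=P$, with eigenvalues in $\{0,\lambda\}$. Let $Z':=PZ$, which is zero if $\lambda=0$. For $u,u'\in U\oplus Z'$, Equation~\eqref{pi} becomes
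\begin{equation}
\label{gram}
B(\partial u,\partial u')=B(Pu,u').
\end{equation}
This form is nondegenerate, so $\partial$ is injective on $U\oplus Z'$. For $u\in\im E$, the vector $(\Pi-\lambda)u=(P-\lambda)u-E^\dagger u$ lies in $\ker\partial$. Since $P-\lambda$ is invertible on $\im E$, we get $\im E\subseteq U+\ker\partial$. Also $Z\subseteq Z'+\ker\partial$. Thus $\partial:U\oplus Z'\to K^0$ is an isomorphism.

Define the level $p$ part of $K^0$ to be
\begin{equation*}
\partial(U^p)\oplus\partial(Z'^{\,p})\quad\text{if }\lambda\geq0,\qquad\qquad
\partial(U^p)\oplus\partial(Z'^{\,p+1})\quad\text{if }\lambda<0.
\end{equation*}
Equation~\eqref{gram} gives orthogonality and Definition~\ref{hodge-definition} (1). We have $\delta\partial u=Pu+Eu$ for $u\in U$ and $\delta\partial u=\lambda u$ for $u\in Z'$, which gives Definition~\ref{hodge-definition} (2).
\end{proof}

\subsection{Vanishing and uniqueness}
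Fix a Hodge decomposition. Sorting the relations of $H_c$ by level shows that the $2n$ operators $X_i,Y_i$ commute, and that
\begin{equation}
\label{moment}
\sum_i\big([X_i^\dagger,X_i]+[Y_i^\dagger,Y_i]\big)=z_c.
\end{equation}
We write $\gr L$ for the resulting module over $A:=\CC[X_1,\dots,X_n,Y_1,\dots,Y_n]\rtimes W$. It is the associated graded module of the {\em Hodge filtration} $F_pL:=\bigoplus_{p'\leq p}L^{p'}$.

\begin{proposition}
\label{vanishing}
If $\lambda>0$, then $(K^\bullet,\partial_X)$ is exact. If $\lambda<0$, then $(K^\bullet,\delta_Y)$ is exact. If $\lambda=0$, the homology of both complexes at $K^k$ is represented by $\ker\square_X=\ker\square_Y$, and this space is isomorphic to the degree $d$ part of $\Tor_k^{\CC[\xx]}(L,\CC)_\chi$.
\end{proposition}

\begin{proof}
The operators $\square_X$ and $\square_Y$ are positive semidefinite, and their kernels represent the two homologies. Everything but the last claim now follows from $\square_X-\square_Y=\lambda$. For the last claim, the complex $(K^\bullet,\partial)$ computes $\Tor$, and \eqref{kahler} gives $\partial\partial^\dagger+\partial^\dagger\partial=\square_X+\square_Y$.
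\end{proof}

\begin{corollary}
\label{criterion}
Let $G$ be an increasing filtration of $L$ by graded $W$-submodules, finite on each $L_d$, with $x_iG_p\subseteq G_p$ and $y_iG_p\subseteq G_{p+1}$, and with $\gr^GL_0$ in level $0$. Suppose that for all $d>0$ and all $\chi$, in the complexes formed from $\gr^GL$,
\begin{enumerate}
\item the map $\partial_X:K^1\to K^0$ is surjective if $\lambda\geq0$, and
\item the map $\delta_Y:K^0\to K^1$ is injective if $\lambda<0$.
\end{enumerate}
Then $G=F$. In particular, the Hodge decomposition is unique.
\end{corollary}

\begin{proof}
The hypotheses say that $G_p(L_d)_\chi$ equals $(\sum_ix_iG_pL_{d-1})_\chi$ if $\lambda\geq0$, and equals $\{u\in(L_d)_\chi:y_iu\in G_{p+1}L_{d-1}\text{ for all }i\}$ if $\lambda<0$. This determines $G$ by induction on $d$. Every Hodge filtration satisfies the hypotheses by Proposition~\ref{vanishing}, since $\Tor_0$ vanishes in positive degree. Finally, $L^p$ is the $B$-orthogonal complement of $F_{p-1}L$ in $F_pL$.
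\end{proof}

\subsection{The bigraded character}
In the character ring of $W$ with an adjoined variable $v$, put $\FF_d:=\sum_p[L_d^p]\,v^{-p}$. Then $\FF_0=[\tau]$, and $\FF_d=0$ for $d<0$. At $v=-1$, the element $\FF_d$ is the equivariant signature of $B$ on $L_d$. Define
\begin{equation}
\alpha_d:=\sum_{k=1}^n(-1)^{k-1}[\wedge^kV^*]\,\FF_{d-k},\qquad
\beta_d:=\sum_{k=1}^n(-1)^{k-1}v^k\,[\wedge^kV^*]\,\FF_{d-k}.
\end{equation}
A second subscript $\chi$ denotes the coefficient of $\chi$.

\begin{theorem}
\label{character}
For $d>0$ we have
\begin{equation*}
\FF_{d,\chi}=\alpha_{d,\chi}\quad\text{if }d>c_\tau-c_\chi,\qquad\qquad
\FF_{d,\chi}=\beta_{d,\chi}\quad\text{if }d<c_\tau-c_\chi.
\end{equation*}
Suppose that $d=c_\tau-c_\chi$. If $L=M_c(\tau)$, then both formulas hold. If $L=L_{r/h}(\triv)$ is a parking space, then
\begin{equation*}
\FF_{d,\chi}=\frac{\beta_{d,\chi}-v^{d/r}\alpha_{d,\chi}}{1-v^{d/r}}.
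\end{equation*}
In these two cases the recursion determines every $\FF_d$.
\end{theorem}

\begin{proof}
The map $\partial_X$ preserves $p$, and $\delta_Y$ preserves $k-p$. The graded Euler characteristics of the two complexes are therefore $\FF_{d,\chi}-\alpha_{d,\chi}$ and $\FF_{d,\chi}-\beta_{d,\chi}$. Proposition~\ref{vanishing} gives the result when $\lambda\neq0$, and also when $L$ is free over $\CC[\xx]$. For a parking space, the Koszul resolution on $\Theta$ shows that $\Tor_k$ lies in degree $kr$. When $\lambda=0$ the common homology is thus confined to $k=d/r$, and $\FF_{d,\chi}-\beta_{d,\chi}=v^{d/r}(\FF_{d,\chi}-\alpha_{d,\chi})$.
\end{proof}

These two vanishing conditions should be compared with the two triangularity conditions defining Macdonald polynomials, and with the stable bases of \cite{GN}.

\subsection{Stability and symmetry}

\begin{lemma}
\label{stability}
Let $I\subseteq\gr L$ be a graded $A$-submodule of finite codimension. The trace of $z_c$ on $(\gr L)/I$ is nonnegative, and it vanishes only if $I=0$ or $I=\gr L$.
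\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $I^\perp$ for the positive form. If $T$ is one of the $X_i$ or $Y_i$, then $T^\dagger$ preserves $I^\perp$. Hence $\tr(\pi[T^\dagger,T]\pi)=\|(1-\pi)T\pi\|^2$ in the Hilbert--Schmidt norm. Now sum over $T$ and apply \eqref{moment}. If the sum vanishes, then $I^\perp$ is stable under every $T$ and $T^\dagger$, so it is an $H_c$-submodule by \eqref{split}.
\end{proof}

\begin{defn}
For an admissible $r$, the {\em bigraded parking character} is
\begin{equation}
\PP_r(w;q,t):=\det(w)\sum_{d,p}\tr(w\mid L_d^p)\,q^{d+p}t^{\mu+p},\qquad L=L_{r/h}(\triv).
\end{equation}
Equivalently, $\PP_r=\det\cdot\,t^\mu\sum_dq^d\FF_d$ with $v=1/(qt)$.
\end{defn}

\begin{proposition}
\label{symmetry}
The $\mathfrak{sl}_2$-action on a parking space $L$ extends to an action of $GL_2(\CC)$ for which $L\otimes\det$ has $W\times GL_2(\CC)$-character $\PP_r$. In particular, $\PP_r$ is a polynomial which is symmetric in $q$ and $t$.
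\end{proposition}

\begin{proof}
Let $I$ be the image of $\sum_iX_i^2$ or of $\sum_iY_i^2$. These are nilpotent $A$-endomorphisms, so $I$ is a proper submodule of $\gr L$ and also a quotient of $\gr L$. By Lemma~\ref{stability}, the traces of $z_c$ on $I$ and on $(\gr L)/I$ are nonnegative. Their sum is zero, since $z_c$ is a sum of commutators. Hence $I=0$.

It follows from \eqref{split} that $\ee$ maps $L_d^p$ to $L_{d+2}^{p-1}$ and that $\ff$ maps $L_d^p$ to $L_{d-2}^{p+1}$. So $\ee$ and $\ff$ change the exponents $(d+p,\mu+p)$ by $(1,-1)$ and $(-1,1)$, while $\hh$ acts by their difference. This gives the action of $GL_2(\CC)$. Since the $x_i$ generate $L$ from $L_0$, we have $d+p\geq0$ whenever $L_d^p\neq0$. Polynomiality follows by symmetry.
\end{proof}

\begin{example}
Let $W=\symm_3$ and $r=4$. The thresholds $c_\triv-c_\chi$ for $\chi=\triv,V,\det$ are $0,4,8$. Theorem~\ref{character} gives the following values of $\FF_0,\dots,\FF_6$:
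\begin{equation*}
1,\quad vV,\quad v+v^2V,\quad v^2+v^2V+v^3\det,\quad v^2+v^3V,\quad v^3V,\quad v^3.
\end{equation*}
Thus $\PP_4=1+(q+t+q^2+qt+t^2)V+(qt+q^3+q^2t+qt^2+t^3)\det$, which is $\nabla e_3$.
\end{example}

\section{Diagonal Coinvariants}
\label{Diagonal}

In this section $W$ is an irreducible Weyl group.

\begin{theorem}
\label{gordon}
We have $\gr L_{1+1/h}(\triv)\otimes\det\cong R_W$. The bigraded character of Gordon's ring $R_W$ is therefore $\PP_{h+1}$, and it is computed by Theorem~\ref{character}.
\end{theorem}

What must be shown is that $\Delta$ generates the $A$-module $\gr L_{1+1/h}(\triv)$. We first prove this for $\gr L_1(\triv)$, using a bimodule to compare $c=1$ with $c=0$. We then move the parameter.

\subsection{A bimodule}
The bimodule below is an algebraic form of the equivariant homology of an affine Springer fiber, as studied in \cite{BAL}. We prove the properties that we need directly. The use of straight paths follows an idea of Webster \cite{We}.

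Regard $\CC[\yy]$ as the ring of polynomial functions on the real span of the coroot lattice $Q$. Let $\widetilde W=W\ltimes Q$, with simple affine roots $a_0,\dots,a_n$, simple reflections $s_0,\dots,s_n$, and open fundamental alcove $\mathcal A$. Inside $\CC(\yy)\rtimes\widetilde W$, the {\em nil-Hecke ring} is generated by $\CC[\yy]$ and the elements $D_i:=a_i^{-1}(1-s_i)$. Each of its elements $\sum_wf_ww$ satisfies the following {\em residue conditions} \cite{GKV}:
\begin{itemize}
\item the poles of the $f_w$ are simple and lie along affine root hyperplanes, and
\item for each affine root $a$, the sum $f_w+f_{s_aw}$ has no pole along $a=0$.
\end{itemize}

The {\em Shi hyperplanes} are $\alpha=0$ and $\alpha=1$ for positive roots $\alpha$. They are the zero sets of the affine roots satisfying $0<a<1$ on $\mathcal A$. Let $\BB$ be the set of elements of the nil-Hecke ring whose coefficients have poles only along Shi hyperplanes. Filter $\BB$ by $\deg\sum_wf_ww:=\max_w\deg f_w$.

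The trigonometric Cherednik algebra $\HH_c$ is generated by $\CC[\yy]$ and a copy of $\widetilde W$ with Coxeter generators $\sigma_i$, subject to $\sigma_if-s_i(f)\sigma_i=c\,D_i(f)$. It is filtered by degree in $\yy$. We have $\HH_0=\CC[\yy]\rtimes\widetilde W$, and $\HH_1$ maps to the nil-Hecke ring by the standard formula $\sigma_i=D_i-s_i$. Let $e_-\in\CC W\subseteq\HH_0$ be the sign idempotent, and put $b_0:=\Delta(\yy)^{-1}e_-$. This is a multiple of the divided difference for the longest element of $W$. So $b_0\in\BB$, and $\sigma_ib_0=-b_0$ for $1\leq i\leq n$.

\begin{lemma}
\label{bimodule}
\begin{enumerate}
\item The space $\BB$ is a filtered $(\HH_1,\HH_0)$-bimodule.
\item The module $\gr\BB$ is free over $\CC[\yy]$ on the left and on the right.
\item We have $\gr\BB\subseteq\Delta(\yy)^{-1}\CC[Q][\yy]\rtimes W$. Consequently $(\gr\BB)e_-=\CC[Q][\yy]\,b_0$.
\end{enumerate}
\end{lemma}

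\begin{proof}
(1) Only left multiplication by $\sigma_i=a_i^{-1}-a_i^{-1}(1+a_i)s_i$ needs comment. Evaluate affine roots at a generic point of the wall $a_i=0$ of $\mathcal A$. This shows that $s_i$ permutes the Shi hyperplanes other than $a_i=1$, which it sends to $a_i=-1$. A pole along $a_i=-1$ is cancelled by the factor $1+a_i$.

(2) An {\em inversion} of $w\in\widetilde W$ is a positive affine root $a$ with $w^{-1}a<0$. Let $\pi_w$ be the product of the inversions of $w$ which define Shi hyperplanes. We construct $b_w\in\BB$ of degree $-\deg\pi_w$ with
\begin{equation}
\label{leading}
b_w=\pm\pi_w^{-1}w+(\text{terms of smaller length}).
\end{equation}
Choose a generic line segment $p(t)$, for $0\leq t\leq1$, from $\mathcal A$ to $w^{-1}\mathcal A$. Away from walls, define $w_t$ by $w_tp(t)\in\mathcal A$. Let $\Sigma_t$ be the set of affine roots $a$ with $0<a(w_tp(t))<t$. Starting from $1$, we maintain an element of the nil-Hecke ring with the following properties. Its poles lie along roots in $\Sigma_t$. Its longest term is $\pm w_t$, divided on the left by the inversions of $w_t$ in $\Sigma_t$. Its degree is the degree of this term. There are three kinds of events.
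\begin{itemize}
\item When $p(t)$ crosses a wall, $w_t$ changes to a longer element $s_iw_t$. We multiply by $D_i$ on the left. The hyperplanes of $\Sigma_t$ form an $s_i$-stable set containing $a_i=0$, so no other poles appear.
\item When a root $a$ leaves $\Sigma_t$ because its value passes above $t$, we multiply by $a$. For the fixed root $a'=w_t^{-1}a$, the affine function $a'(p(t))-t$ is increasing. So $a'(p(0))<0$, and $a$ is an inversion of $w_t$.
\item When a root enters $\Sigma_t$ because its value passes below $t$, we do nothing. By the same argument, this root is not an inversion.
\end{itemize}
At $t=1$ we obtain \eqref{leading}.

Now let $w$ have maximal length in the support of an element of $\BB$. If $f_w$ has a pole along a positive affine root $a$, then $s_aw$ is also in the support, so $a$ is an inversion of $w$. Hence $\pi_wf_w$ is a polynomial. We can remove the term $f_ww$ without raising the degree, by subtracting either a left or a right polynomial multiple of $b_w$. The symbols of the $b_w$ are thus a basis of $\gr\BB$ on either side.

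(3) Let $\sum_wf_ww\in\BB$ have degree $p$, and fix a positive root $\alpha$. Let $g_w$ be the degree $p+2$ part of $\alpha(\alpha-1)f_w$. It is regular along $\alpha=0$. By the residue conditions, its restriction to $\alpha=0$ changes sign when $w$ is replaced by $s_\alpha w$ or by $s_{1-\alpha}w$. These two reflections generate an infinite group, and the support is finite, so the restriction is zero. The degree $p$ part of $f_w$ therefore has at most a simple pole along $\alpha=0$.
\end{proof}

We next pass to the rational Cherednik algebra. The algebra $\HH_c$ acts faithfully on $\CC[Q]$, with a linear function $y$ acting by Cherednik's operator \cite{Ch}
\begin{equation*}
\partial_y-c\sum_{\alpha>0}\frac{y(\alpha^\vee)}{1-e^{-\alpha^\vee}}(1-s_\alpha)+\frac c2\sum_{\alpha>0}y(\alpha^\vee).
\end{equation*}
This differs from the rational Dunkl operator by an element of $\CC[[\xx]]\rtimes W$. Completing at the identity of the torus therefore identifies $\HH_c$ with $\widehat H_c:=\CC[[\xx]]\otimes_{\CC[\xx]}H_c$, preserving filtrations and symbols.

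By Lemma~\ref{bimodule} (3), each filtered piece of $\BB$ is finitely generated over $\CC[Q]^W$ on either side. The two actions agree on $\gr\BB$, so they define the same adic topology. Completing each piece gives a filtered $(\widehat H_1,\widehat H_0)$-bimodule $\widehat\BB$, whose filtration begins in degree $-N$. From now on the $y_i$ denote the rational generators.

Completion is flat, so the left and right Koszul complexes of $\yy$ on $\KK:=\gr\widehat\BB$ have no higher homology. Consequently
\begin{equation}
\label{strict}
\gr(\widehat\BB/\widehat\BB\yy)=\KK/\KK\yy\qquad\text{and}\qquad\gr(\widehat\BB/\yy\widehat\BB)=\KK/\yy\KK.
\end{equation}
Invariants act in the same way on both sides of $\KK$, so these quotients are finitely generated over $\CC[[\xx]]$.

\subsection{The parameter $c=1$}
Let $G$ be the filtration of $L_1(\triv)=\CC[\xx]$ given by $G_p:=\CC[\xx]\cdot\CC[\yy]_{\leq p}\cdot\Delta$. At this parameter $\lambda=d+\kappa_\chi-N$.

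\begin{proposition}
\label{cyclic}
Up to a shift, $G$ is the Hodge filtration. In particular, $\Delta$ generates $\gr L_1(\triv)$.
\end{proposition}

\begin{proof}
We check the two conditions of Corollary~\ref{criterion}. An invariant of positive degree in $\CC[\yy]$ kills $\Delta$. So $\gr^G\CC[\xx]$, modulo the images of the $X_i$, is a quotient of $C\otimes\det$, with $C_j$ placed in degree $d=N-j$. Any $\chi$ occurring there in degree $d>0$ occurs in $C_d$. It has $\lambda<0$ by \eqref{fake}, which proves condition (1).

For condition (2), we first realize $G$ using $\widehat\BB$. For $a\in\{\ee,\ff,\hh\}$, put $(\ad a)b:=ab-ba$. The symbol of $a$ is invariant, so $\ad\ee$, $\ad\hh$ and $\ad\ff$ have filtered degrees $-1$, $0$ and $1$. By Lemma~\ref{bimodule} (3) we have $(\ad\ee)b_0=0$ and $(\ad\ff)b_0=(g_0+\sum_ig_iy_i)b_0$ for some $g_i\in\CC[[\xx]]$. Hence $(\ad\hh)b_0=-(\sum_ig_ix_i)b_0$. This coefficient is invariant and has no constant term. After multiplying $b_0$ by an invariant unit of $\CC[[\xx]]$, we may assume that $(\ad\hh)b_0=0$.

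The $\widehat H_1$-module $\widehat M:=(\widehat\BB/\widehat\BB\yy)e_-$ is nonzero, and $b_0$ generates $\gr\widehat M$. On $\widehat M$ we have $\hh=\ad\hh+n/2$. Since $\widehat M$ is finitely generated over $\CC[[\xx]]$, it is the completion of a module in category $\mathcal O$ \cite[Thm.~2.3]{BE}, and hence of a direct sum of modules $M_1(\tau)$. The alternating vector $b_0$ has $\hh$-eigenvalue $n/2$, so its component in $M_1(\tau)$ has degree $\kappa_\tau$. Thus $\tau\otimes\det$ occurs in $C_j$ for some $j\leq\kappa_\tau$, and $\tau$ occurs in $C_{N-j}$. Now \eqref{fake} forces $\tau=\triv$. Each component of $b_0$ is then a multiple of $\Delta$. We conclude that $\widehat M\cong\CC[[\xx]]$ with $b_0\mapsto\Delta$, and that the filtration of $\widehat M$ is the completion of $G$, up to a shift.

Suppose that a nonzero element of $\gr^G\CC[\xx]$, of degree $d$ and type $\chi$, is killed by every $Y_i$. By \eqref{strict}, it gives an element of $\KK/\KK\yy$ which is killed by $\yy$ on the left and has $\ad\hh$-eigenvalue $d-N$. Compute the $n$th homology of the two-sided Koszul complex of $\yy$ on $\KK$ in the two possible orders. This gives an isomorphism
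\begin{equation*}
\{u\in\KK/\KK\yy:\yy u=0\}\otimes\wedge^nV\ \cong\ \{u\in\KK/\yy\KK:u\yy=0\}\otimes\wedge^nV.
\end{equation*}
It respects $\ad\hh$ and both actions of $W$. The left copy of $W$ acts on the first factor $\wedge^nV$, and the right copy acts on the second. Hence $d-N$ is an eigenvalue of $\ad\hh$ on the part of $\KK/\yy\KK$ of left type $\chi\otimes\det$.

Let $\widehat N$ be the corresponding part of $\widehat\BB/\yy\widehat\BB$. Left multiplication by $\hh$ acts on $\widehat N$ as $-z_1/2=-n/2-\kappa_\chi$. On the right, $\widehat N$ is a module over formal differential operators which is finitely generated over $\CC[[\xx]]$. So it is free over $\CC[[\xx]]$ on vectors $u$ with $u\yy=0$. For homogeneous $g\in\CC[\xx]$ we have $ug\hh=-(n/2+\deg g)ug$, and therefore
\begin{equation*}
(\ad\hh)(ug)=(\deg g-\kappa_\chi)\,ug.
\end{equation*}
The filtered pieces of $\widehat N$ are closed and $\ad\hh$-stable, so they are completions of graded submodules. All eigenvalues of $\ad\hh$ on $\gr\widehat N$ are thus at least $-\kappa_\chi$. By \eqref{strict} we get $d-N\geq-\kappa_\chi$, that is, $\lambda\geq0$. This proves condition (2).
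\end{proof}

\subsection{Moving the parameter}
Write $T_c:=\gr L_c(\triv)$ and $c_0:=1+1/h$.

\begin{lemma}
\label{comparison}
Let $1\leq c<c_0$ and $c\leq c'\leq c_0$. There is a unique $A$-linear map $\psi:T_c\to T_{c'}$ which preserves degree and level and sends $1$ to $1$. If $c'<c_0$, it is an isomorphism.
\end{lemma}

\begin{proof}
Suppose that $\psi$ has been defined in degrees less than $d$, and fix $\chi$. We use Proposition~\ref{vanishing}, noting that $L_c(\triv)=\CC[\xx]$ has no $\Tor$ in positive degree.

If $\lambda_c\geq0$, then in the source $K^0$ is the cokernel of $\partial_X:K^2\to K^1$. So there is a unique extension satisfying $\psi\partial_X=\partial_X\psi$. If $\lambda_c<0$, then $\lambda_{c'}<0$, because $\lambda_c=d-c(N-\kappa_\chi)$ is nonincreasing in $c$. In the target, $K^0$ is then the kernel of $\delta_Y:K^1\to K^2$. So there is a unique extension satisfying $\delta_Y\psi=\psi\delta_Y$. In either case $\psi$ already commutes with $\delta_Y\partial_X=-\partial_X\delta_Y$ on $K^1$. The remaining relation follows from the surjectivity of $\partial_X$ in the first case, and from the injectivity of $\delta_Y$ in the second.

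Now let $c'<c_0$ and fix a bound on $d$. By uniqueness, the maps $\psi$ are compatible with composition. After subdividing $[c,c']$, we may therefore assume that $\lambda_c>0>\lambda_{c'}$ never occurs within this bound. Then the two spaces $K^0$ are both cokernels or both kernels, and $\psi$ is bijective by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gordon}]
Let $I\neq0$ be the image of $T_1\to T_{c_0}$. By Lemma~\ref{comparison}, it is a finite-dimensional quotient of $T_c$ for every $c\in[1,c_0)$. Lemma~\ref{stability} gives $\tr(z_c\mid I)\geq0$ for these $c$, and hence for $c=c_0$ by continuity. The trace of $z_{c_0}$ on $T_{c_0}$ is zero, so its trace on $T_{c_0}/I$ is at most zero. Applying Lemma~\ref{stability} at $c_0$ gives $I=T_{c_0}$.

By Proposition~\ref{cyclic}, the module $T_{c_0}$ is therefore generated by its alternating vector $\Delta$ of degree $N=\mu$. This vector has exponents $(0,0)$ in $\PP_{h+1}$: its two exponents are equal, and its $q$-exponent is at most that of $1$, which is $0$. By \eqref{split}, the operators $x_i$ and $y_i$ raise the total degree in $q,t$ by at most one, with leading terms $X_i$ and $Y_i$. So Gordon's filtration is the filtration by total degree, and its associated graded module is $T_{c_0}$.
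\end{proof}

\section{Dihedral Sieving}
\label{Dihedral}

Let $D_k$ be the group of maps $z\mapsto\zeta z$ and $z\mapsto\zeta\bar z$ of $\CC=\RR^2$, where $\zeta^k=1$. For a polynomial $\PP$ which is symmetric in $q,t$, we write $\PP(g)$ for its value at the eigenvalues of $g\in D_k$. These are $(\zeta,\zeta^{-1})$ for a rotation and $(1,-1)$ for a reflection.

\subsection{The Milnor locus}
Assume that we are in the real case with $n\geq2$. Let $r$ be admissible, let $L=L_{r/h}(\triv)$, and put $k:=r+1$. We may take the $\theta_i$ to have real coefficients. Define
\begin{equation}
f:=\sum_ix_i\theta_i,\qquad \MM:=\{u\in V:f(u)=1\}.
\end{equation}
The polynomial $f$ is a real invariant of degree $k$. So the action of $W\times D_k$ on $V=\RR^n\otimes_\RR\CC$ preserves $\MM$.

The $\theta_i$ span the lowest degree of a submodule of $M_{r/h}(\triv)$, so they are killed by the $y_j$. Applying Lemma~\ref{homotopy} to $\sum_i\theta_i\otimes x_i$ gives $\partial f/\partial x_i=y_if=k\theta_i$. Thus $f$ has an isolated singularity, with Jacobian ring $L$ and Milnor fiber $\MM$. The reduced cohomology of $\MM$ lies in degree $n-1$. We write $\mathrm{Eu}$ for the topological Euler characteristic.

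\begin{theorem}
\label{dihedral}
There is a character $\varepsilon:D_k\to\{\pm1\}$ such that $(w,g)\in W\times D_k$ has trace $\varepsilon(g)\,\PP_r(w;g)$ on $H^{n-1}(\MM;\CC)$. Equivalently,
\begin{equation*}
\mathrm{Eu}\big(\MM^{(w,g)}\big)=1+(-1)^{n-1}\varepsilon(g)\,\PP_r(w;g).
\end{equation*}
If $W$ is a Weyl group and $r=h+1$, then $H^{n-1}(\MM;\CC)\cong R_W\otimes\varepsilon$ as $W\times D_{h+2}$-modules.
\end{theorem}

\begin{proof}
The two formulas are equivalent by the Lefschetz fixed point theorem, and the last claim then follows from Theorem~\ref{gordon}. As a representation of the linear symmetries of $f$, the space $H^{n-1}(\MM)$ is the Jacobian ring times the volume form \cite{OS}. This proves the theorem for rotations, with $\varepsilon(\zeta):=\zeta^{n+\mu}=\zeta^{nk/2}\in\{\pm1\}$.

For reflections, we compare both sides with a signature. Let $\mathrm{Res}:L\to\CC$ be a nonzero real functional supported on the socle $L_{2\mu}$. On $L_\mu$, consider the nondegenerate $W$-invariant Hermitian form $S(g_1,g_2):=\mathrm{Res}(g_1\bar g_2)$, where the bar conjugates coefficients. Let $\mathrm{sig}$ be its equivariant signature, a virtual character of $W$. If $J$ is a $W$-equivariant involution of $L_\mu$ for which $S(\,\cdot\,,J\,\cdot\,)$ is Hermitian and definite, then $\tr(wJ)=\pm\mathrm{sig}(w)$. Here and below, the signs do not depend on $w$. We find two such involutions.

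Let $\phi$ be the action on $L$ of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in SL_2$. It conjugates $x_i$ to $\pm y_i$, maps $L_d$ to $L_{2\mu-d}$, and restricts to a level-preserving involution of $L_\mu$. We may take $\mathrm{Res}=B(\,\cdot\,,\phi(1))$, and then
\begin{equation*}
S(g_1,g_2)=B\big(g_1,g_2(\yy)\phi(1)\big)=\pm B(g_1,\phi g_2).
\end{equation*}
By Theorem~\ref{hodge}, the operator $J:=(-1)^p\phi$ is an involution of the required kind. By Proposition~\ref{symmetry}, it is, up to sign, the action of an antidiagonal matrix with eigenvalues $1,-1$. Only $L_\mu$ contributes to the trace of such a matrix on $L$. Hence
\begin{equation}
\label{first-signature}
\PP_r(w;1,-1)=\pm\det(w)\,\mathrm{sig}(w).
\end{equation}

Let $\gamma$ be complex conjugation on $\MM$. Consider the smooth hypersurfaces $\overline\MM=\{f=x_0^k\}\subseteq\mathbb P^n$ and $\MM_\infty=\{f=0\}\subseteq\mathbb P^{n-1}$. By the Gysin sequence, $H^{n-1}(\MM)$ is an extension of their primitive middle cohomologies. The sequence respects all our actions, up to a sign for $\gamma$ on the second term. Exactly one of these hypersurfaces has even dimension, say $2e$. The complex linear map $\gamma^*$ exchanges the Hodge types $(i,j)$ and $(j,i)$. So only the primitive $H^{e,e}$ of that hypersurface contributes to the trace of $w\zeta\gamma$.

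Griffiths's residue map $g\mapsto\omega_g$ identifies this space with the middle degree of the Jacobian ring of the hypersurface, times the volume form \cite{Gr}. The cup product $\omega_{g_1}\cup\omega_{g_2}$ is a fixed nonzero multiple of the socle coefficient of $g_1g_2$ \cite{CG}. For $\MM_\infty$, the middle degree is $L_\mu$. For $\overline\MM$, it is the sum of the spaces $L_d\,x_0^{\mu-d+k/2-1}$ with $|d-\mu|<k/2$. Rotations act on these through the distinct characters $\zeta^{d+n}$, and $\gamma$ inverts these characters. In both cases only a copy of $L_\mu\otimes\det$ contributes, and $\zeta$ acts on it by $\varepsilon(\zeta)$.

Since $f$ is real, $\overline{\gamma^*\omega_g}=\pm\omega_{\bar g}$. So $S(g_1,g_2)$ is proportional to $\omega_{g_1}\cup\overline{\gamma^*\omega_{g_2}}$. The form $\omega\cup\overline{\omega'}$ is definite on primitive $H^{e,e}$ by the Hodge--Riemann relations. Thus $\gamma^*$ is a second involution of the required kind, and the trace of $w\zeta\gamma$ is $\pm\varepsilon(\zeta)\det(w)\,\mathrm{sig}(w)$, with a sign independent of $\zeta$. Either value of $\varepsilon(\gamma)$ extends $\varepsilon$ to a character of $D_k$, so \eqref{first-signature} finishes the proof.
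\end{proof}

Averaging over a subgroup $G\subseteq W$ shows that the bigraded Hilbert series of the $G$-invariants in $L\otimes\det$ sieves the action of $D_k$ on $\MM/G$ in the same sense. This is a dihedral counterpart of the sieving theorem for orbit sets in \cite{OR}.

\subsection{Polygon dissections}
In this subsection $W=\symm_n$, which has rank $n-1$. Fix $m\geq1$ and put $k:=mn+2$. A {\em labeled dissection} is a dissection of the regular $k$-gon by noncrossing diagonals into labeled cells. Each cell has $mj+2$ sides for some $j\geq1$ and is labeled by a $j$-element set, and these sets partition $\{1,\dots,n\}$. The group $\symm_n\times D_k$ acts on labeled dissections. If $(w,g)$ fixes a labeled dissection $\pi$, let $o(g,\pi)$ be the number of orbits of $g$ on its diagonals. Let $\Lambda_g$ be the Frobenius image of the class function
\begin{equation*}
w\longmapsto\sum_{(w,g)\cdot\pi=\pi}(-1)^{o(g,\pi)}.
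\end{equation*}

\begin{proposition}
\label{dissections}
There is a character $\varepsilon':D_k\to\{\pm1\}$ such that $\Lambda_g=(-1)^{n-1}\varepsilon'(g)\,(\nabla^me_n)(g)$ for all $g\in D_k$.
\end{proposition}

This is a type A sieving identity of the kind conjectured in \cite{JV}, and its proof is a direct computation. For $m=1$, it combines with Theorem~\ref{dihedral} to show that labeled dissections and the Milnor fiber have the same reduced equivariant Euler characteristic, up to a character of $D_k$.

\begin{proof}
We use two specializations due to Garsia and Haiman \cite{GH}. At $t=1/q$, we have $\nabla^me_n=q^{-m\binom n2}e_n\big[X[k-1]_q\big]/[k-1]_q$. At $t=1$, the series $\mathsf A(z):=\sum_nz^n\nabla^me_n$ is the unique solution of
\begin{equation}
\label{lagrange}
\mathsf A(z)=\sum_{j\geq0}q^{m\binom j2}e_jz^j\,\mathsf A(z)\mathsf A(qz)\cdots\mathsf A(q^{mj-1}z).
\end{equation}

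Put $\mathsf H(z):=\sum_jh_jz^j$, and let plethysm with $p_a$ send $z$ to $z^a$. An orbit of $a$ cells with $mj+2$ sides contributes the factor $p_a[h_j]$ to $\Lambda_g$. Let $\mathsf T$ count dissections with a marked side, including the bare edge, where each cell has weight $-h_jz^j$. Removing the cell at the marked side gives $\mathsf T=1/\mathsf H(z\mathsf T^m)$. By Lagrange inversion,
\begin{equation*}
[z^l]\,\mathsf T^b=\frac b{b+ml}\,[z^l]\,\mathsf H(z)^{-b-ml}.
\end{equation*}
For $g=1$ we have $\Lambda_1=-[z^n]\mathsf T$, which is the claimed value.

Let $g$ be rotation by $\zeta$, of order $a>1$. A fixed dissection has a central cell with $mj+2$ sides, where $j=0$ stands for a diameter. Marking a corner of this cell gives
\begin{equation*}
\Lambda_g=\sum_{j+al=n}\frac k{mj+2}\,h_j\,p_a\big[[z^l]\mathsf T^{(mj+2)/a}\big]
=[z^n]\prod_{b=1}^{k-1}\mathsf H(\zeta^bz)^{-1}
=(-\zeta)^ne_n\big[X[k-1]_q\big]\Big|_{q=\zeta}.
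\end{equation*}
Since $[k-1]_\zeta=-\zeta^{-1}$, this is the claim with $\varepsilon'(\zeta)=\zeta^{(n-1)k/2}$.

For reflections, put $\rho:=\sqrt{p_2[\mathsf T]}$, so that $\rho^2\mathsf H(z\rho^m)\mathsf H(-z\rho^m)=1$. Let $h_+$ and $h_-$ be the sums of the terms $h_jz^j\rho^{mj}$ with $mj$ even and odd, respectively. Decompose a fixed dissection along the chain of cells meeting the axis. If the axis bisects a side, then $\Lambda_g=-[z^n]\mathsf U$. If it joins two vertices, then $\Lambda_g=[z^n]\mathsf U'$. Here
\begin{equation*}
\mathsf U=1-\rho h_--(h_+-1)\mathsf U=\frac{1-\rho h_-}{h_+},\qquad
\mathsf U'=\rho^2h_+-\frac{(\rho h_-)^2}{h_+}.
\end{equation*}

Set $q=-1$ in \eqref{lagrange}. If $m$ is even, the solution is $\mathsf A(z)=1/\mathsf H(-z\rho^m)$, so $\mathsf U=\mathsf A(-z)$ and $\mathsf U'=\mathsf A(z)$. If $m$ is odd, then $\mathsf U'=1/h_+$, and the solution is given by $\mathsf A(-iz)=(1-i\rho h_-)/h_+$. Indeed, this series satisfies $\mathsf A(-iz)\mathsf A(iz)=\rho^2$, and \eqref{lagrange} then reduces to $\mathsf A(-iz)(1+i\rho h_-)=\rho^2h_+$.

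In every case $\Lambda_g=\pm(\nabla^me_n)(g)$. When $k$ is even, the signs for the two classes of reflections differ by the factor $(-1)^{n-1}=\varepsilon'(e^{2\pi i/k})$. So the signs extend $\varepsilon'$ to a character of $D_k$.
\end{proof}

\section{Conclusion}
\label{Conclusion}

The sign component of $\PP_r$ is a symmetric $q,t$-Catalan polynomial for every real reflection group and every admissible $r$. We have identified $\PP_r$ with a quotient of the diagonal coinvariants only for Weyl groups and $r=h+1$. The lattice enters only through the bimodule $\BB$, so a proof of Proposition~\ref{cyclic} that avoids it would extend Theorem~\ref{gordon} to noncrystallographic groups. Outside type A, we have not compared the Milnor fiber with the cluster parking functions of \cite{JV}. An equivariant homotopy equivalence between them would turn Theorem~\ref{dihedral} into a statement about finite sets.

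For a general simple module, Theorem~\ref{character} leaves the step $d=c_\tau-c_\chi$ undetermined. Suppose that the level $p$ of a class in $\Tor_k$ were constrained so that $2p-k$ is a known function of $c$, $\tau$ and $\chi$. Then the two Euler characteristics would determine this step as well. The recursion would compute the characters of all simple modules in category $\mathcal O$, for every complex reflection group. We do not know whether such a constraint holds.

\end{document}
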